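\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\om}{\omega}
\newcommand{\Res}{\mathrm{Res}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Resonances of the stochastic Navier--Stokes equations]
{Trace formula and counting law for the resonances of the two dimensional
stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a two dimensional periodic fluid of arbitrary positive viscosity
is driven by a white in time force whose Fourier amplitudes are comparable to a
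power of the wave number. The corresponding Markov semigroup is known to have a
spectral gap. We describe the spectrum that lies behind the gap. It consists of
isolated resonances, which govern the time correlations to every exponential
order and satisfy a trace formula. There are infinitely many of them, and their
number in the half-plane $\Re z\ge -R$ is $\exp\{R^{1/2+o(1)}\}$. In
particular, the optimal rate of mixing is finite.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $\{P^t,\,t\ge0\}$ is the transition semigroup of a Markov process
with a unique invariant measure $\mu_*$. Much of what is known about the long
time statistics of such processes comes from one spectral fact: on a suitable
space of observables the eigenvalue $1$ is separated from the rest of the
spectrum. Komorowski and Walczuk \cite{KW} showed that a gap in the Wasserstein
metric, together with moment bounds, yields the law of large numbers and the
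central limit theorem for additive functionals. Their principal example is the
two dimensional stochastic Navier--Stokes system. For this system exponential
mixing has been established, in various metrics and for various forces, in
\cite{BKL,GM,HM} and in the works surveyed in \cite{KS}.

A gap is a one-sided piece of information. It bounds the decay of correlations
from above, but it does not tell whether there is a true rate of decay. One
would like to have an expansion
\begin{equation}\label{expansion}
P^tf\sim\langle\mu_*,f\rangle+\sum_{j\ge1}e^{z_jt}f_j(t),\qquad t\to+\infty,
\end{equation}
with $f_j$ polynomial in $t$, and to know how many terms it contains. The
exponents $z_j$ are called \emph{resonances}. They are the poles of the power
spectra of the process.

Resonances were introduced for hyperbolic dynamics by Pollicott \cite{Pol} and
Ruelle \cite{Rue}. For finite dimensional stochastic equations, and for their
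use in geophysical modelling, see \cite{CTDN}. In the absence of reversibility
their existence is a delicate matter. A compact operator need not have any
non-zero eigenvalue, and a hyperbolic automorphism of a torus has no
non-trivial resonance, see \cite{Adam}. The usual source of lower bounds is a
trace formula, as in \cite{JZ}. In infinite dimensions the spectrum is known
for linear equations, through second quantization, see \cite{vN}. For the
Navier--Stokes system with a spatially correlated force, which is nonlinear,
non-reversible and has no explicit invariant measure, we are not aware of any
earlier proof that even one non-zero resonance exists.

In the present article we prove \eqref{expansion}, a trace formula and a
two-sided counting law for this system, see Theorem \ref{main} below. If
$N(R)$ denotes the number of resonances with $\Re z\ge-R$, then
$$
c\,\frac{\sqrt R}{\log^3R}\le\log N(R)\le C\sqrt R\,\log^3R .
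$$
Up to the logarithms this is the growth found by Hardy and Ramanujan \cite{HR}
for the number of partitions of an integer. No smallness of the Reynolds number
is assumed. The force has to act on all Fourier modes, with amplitudes
comparable to a power of the wave number. For exact power laws Coe, Hairer and
Tolomeo \cite{CHT} have recently shown that $\mu_*$ is equivalent to a Gaussian
measure. That result is qualitative, and we do not use it. We also point out
that compactness of $P^t$, taken alone, is close to known consequences of the
strong Feller property and a strong Lyapunov condition, see \cite{Wu}. The main
content of the theorem is the trace formula and the two bounds on $N(R)$.

Section \ref{sec-appl} contains two applications. The first identifies the
optimal rate of mixing and shows that it limits the rate of any Wasserstein
contraction of the kind assumed in \cite{KW}. The second gives expansions, to
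all exponential orders, of the variance and of the characteristic function of
an additive functional.

We close with an outline of the proof. For the upper bound we compare two
costs. Keeping the $H^1$ norm of the vorticity above $L$ for a time $t$ has
probability of order at most $e^{-ctL^2}$. On the other hand, all transition
probabilities issued from the $H^1$ ball of radius $L$ are essentially
dominated by one measure of mass $\exp\{CL\log^3L\}$. The first cost prevails,
so $P^t$ factors through a Hilbert--Schmidt operator. For the lower bound we
write the trace as an integral over loops $x\to y\to x$ and test it against a
symmetric law of $(x,y)$, built from the reversible Stokes system. Under this
law $x$ and $y$ share an amount of information of order $1/t$, while forcing
the fluid to follow it costs only $O(t^{-3/4})$.

Several tools are borrowed. The iterated covering is the one used for
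exponential attractors \cite{EFNT}, and the logarithmic estimates are of
Brezis--Gallou\"et type \cite{BG}. Coupling by a change of measure comes from
\cite{ATW}. Steering the low modes and letting the high ones follow is the
method of \cite{BKL,EMS}, and comparison with the linear equation goes back to
\cite{MS}. Factorization through $L^2$ is a standard device in the study of
eigenvalues \cite{Pie}.

\section{Preliminaries and the statement of the main result}

\subsection{Notation}
Let $\bbT^2=\bbR^2/(2\pi\bbZ)^2$ and let $\{e_k,\,k\in\bbZ^2\setminus\{0\}\}$
be the real trigonometric orthonormal base of the space $H$ of square
integrable, zero mean functions, so that $-\Delta e_k=|k|^2e_k$. The Sobolev
space $H^\alpha$ carries the norm
$|x|_\alpha^2=\sum_k|k|^{2\alpha}\langle x,e_k\rangle^2$, and $|x|:=|x|_0$.
We write $\cK x:=\nabla^\perp\Delta^{-1}x$ for the velocity with vorticity $x$
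and $B(x,y):=\cK x\cdot\nabla y$. The equation under study is
\begin{equation}\label{nse}
d\om_t=[\nu\Delta\om_t-B(\om_t,\om_t)]\,dt+Q\,dW_t,\qquad \om_0=x\in H.
\end{equation}
Here $\nu>0$, $W$ is a cylindrical Wiener process on $H$ and $Qe_k=q_ke_k$.

If $\mu$ is a measure on $H$, then $\mu\otimes P^t$ stands for the measure
$\mu(dx)P^t(x,dy)$ on $H\times H$. Put
$$
V(x):=\exp\{\eta|x|^2\},\qquad 0<\eta\le\eta_0:=\frac{\nu}{8\max_kq_k^2}.
$$
The space $B_V$ consists of complex Borel functions on $H$ with
$\|f\|_V:=\sup|f|/V<\infty$, and $B_b$ is the space of bounded ones.

\subsection{Statement of the main result}
We make two hypotheses on the force:
\begin{itemize}
\item[H0)] there are $\beta>1$ and $C>0$ such that $q_k\le C|k|^{-\beta}$ for
all $k$,
\item[H1)] there is $c>0$ such that $q_k\ge c|k|^{-\beta}$ for all $k$, with
the same $\beta$.
\end{itemize}
The following facts can be found in Chapter 2 and Section 3.5 of \cite{KS}.
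Equation \eqref{nse} has a pathwise unique solution $\om^x$, with trajectories
in $C([0,\infty);H)\cap L^2_{loc}([0,\infty);H^1)$. The solutions form a
strong Markov family, with semigroup $\{P^t,\,t\ge0\}$. There is a unique
invariant probability measure $\mu_*$, and
\begin{equation}\label{erg}
\lim_{t\to+\infty}P^t\varphi(x)=\langle\mu_*,\varphi\rangle,\quad
\forall\,x\in H,
\end{equation}
for every bounded $\varphi$ that is Lipschitz in the norm $|\cdot|_{-1}$.

\begin{thm}\label{main}
Suppose that $\nu>0$ and that H0), H1) hold. Then the following are true.
\begin{enumerate}
\item[1)] (the resonance expansion) The operators $P^t$, $t>0$, are compact on
$B_V$. There are a set $\Res\subset\bbC$, finite in each half-plane
$\{\Re z\ge-R\}$, and non-zero, mutually annihilating, finite rank projections
$\Pi_z$, $z\in\Res$, commuting with the semigroup, such that
$e^{-zt}P^t\Pi_z$ is a polynomial in $t$ and, for each $R>0$,
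\begin{equation}\label{exp-R}
\Big\|P^t-\sum_{z\in\Res,\ \Re z\ge-R}P^t\Pi_z\Big\|_{B_V\to B_V}
\le C_Re^{-Rt},\quad\forall\,t\ge0.
\end{equation}
We have $0\in\Res$, $\Pi_0f=\langle\mu_*,f\rangle$, and $\Re z<0$ for all other
$z\in\Res$. The set $\Res$ and the ranks of $\Pi_z$ do not depend on $\eta$.

\item[2)] (the trace formula) Let $z_0,z_1,\dots$ list the resonances, each $z$
being repeated $\operatorname{rank}\Pi_z$ times. For every $t>0$ there are a
probability measure $m$ and a jointly measurable function $p_t$ such that
$P^t(x,dy)=p_t(x,y)m(dy)$ for all $x\in H$. For any such $m$ and $p_t$
\begin{equation}\label{trace}
\sum_je^{2tz_j}=\iint p_t(x,y)\,p_t(y,x)\,m(dx)m(dy),
\end{equation}
and the series converges absolutely.

\item[3)] (the counting law) There are $c,C>0$ such that for all sufficiently
small $t>0$
\begin{equation}\label{trace-bds}
\exp\Big\{\frac ct\Big\}\le\sum_je^{2tz_j}\le\sum_je^{2t\Re z_j}
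\le\exp\Big\{\frac Ct\log^6\frac1t\Big\},
\end{equation}
and for all sufficiently large $R$ the function $N(R):=\#\{j:\Re z_j\ge-R\}$
satisfies
\begin{equation}\label{count}
c\,\frac{\sqrt R}{\log^3R}\le\log N(R)\le C\sqrt R\,\log^3R.
\end{equation}
\end{enumerate}
\end{thm}

{\bf Remark 1.} If $B$ is removed from \eqref{nse}, the resonances are the
finite sums $-\nu\sum_kn_k|k|^2$ with integers $n_k\ge0$, see \cite{vN}. The
Tauberian theorem of \cite{HR} then gives $\log N(R)\sim(2\pi^3R/3\nu)^{1/2}$.
Thus \eqref{count} says that, up to logarithmic factors in $\log N(R)$, the
nonlinearity does not change the growth of the spectrum, however small the
viscosity is.

{\bf Remark 2.} We do not know whether the exact asymptotics of Remark 1 holds
for \eqref{nse}. Our method does not cover the finitely many forced modes of
\cite{HM}, and it does not give a spectral gap in $L^2(\mu_*)$.

Parts 1) and 2) are proved in Section \ref{sec-upper}, and part 3) in Section
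\ref{sec-lower}.

\section{Some consequences of the hypotheses}

The substitution $\om_t=\nu\tilde\om_{\nu t}$ replaces $\nu$ by $1$ and $Q$ by
$\nu^{-3/2}Q$, so from now on $\nu=1$. Constants $c,C>0$ may change from line
to line and depend only on $Q$ and $\eta$. We fix exponents
\begin{equation}\label{ss}
\max\{1,\beta-\tfrac1{10}\}<s<\bar s<\beta.
\end{equation}
By H1) we have $|Q^{-1}x|\le C|x|_\beta\le C|x|_{s+1}$. Since
$B(x,y)=\operatorname{div}(y\,\cK x)$ and functions from $H^{\alpha+1}$ are
multipliers of $H^\alpha$,
\begin{equation}\label{prod}
|B(x,y)|_{\alpha-1}\le C_\alpha|x|_\alpha|y|_\alpha,\qquad\alpha\ge1.
\end{equation}

Let $Z_r:=\int_0^re^{(r-r')\Delta}Q\,dW_{r'}$. By H0) this Gaussian process is
continuous in $H^{\bar s}$. For $r\le\theta$ the variance of any unit linear
functional of $Z_r\in H^{\bar s}$ is at most
$\theta\sup_k|k|^{2\bar s}q_k^2\le C\theta$. Gaussian concentration \cite{Led}
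therefore provides $A_0\ge1$ such that
\begin{equation}\label{borell}
\bbP\Big[\sup_{r\le\theta}|Z_r|_{\bar s}\ge A\Big]\le e^{-cA^2/\theta},
\quad\forall\,A\ge A_0,\ \theta\in(0,1].
\end{equation}

It\^o's formula gives $d|\om|^2=(-2|\om|_1^2+\operatorname{tr}Q^2)dt+
2\langle Q\om,dW\rangle$. If $0<a\le4\eta_0$, then
$2a^2|Q\om|^2\le a|\om|_1^2$, and the exponential supermartingale inequality
yields
\begin{equation}\label{lyap}
\bbE\exp\Big\{a|\om^x_t|^2+a\int_0^t|\om^x_r|_1^2\,dr\Big\}
\le\exp\{a|x|^2+at\operatorname{tr}Q^2\}.
\end{equation}
In particular $P^t$ is bounded on $B_V$, uniformly for $t\le1$.

\begin{lemma}\label{girsanov}
Suppose that $h$ is progressively measurable and
$\int_0^t|Q^{-1}h_r|^2dr\le\kappa$ a.s. for a constant $\kappa$. Let
$\tilde\om$ solve \eqref{nse} with the additional drift $h$, from an initial
condition with law $\mu$ that is independent of the future noise. Then there
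is a random variable $\cE>0$ such that
$$
\bbE[\cE\,1_S(\tilde\om_0,\tilde\om_t)]=(\mu\otimes P^t)(S)
$$
for all Borel $S\subset H\times H$. Moreover $\bbE\,\cE^{-1}\le e^\kappa$, and
$\bbP[\cE<1/e]\le e^{-1/(8\kappa)}$ when $\kappa\le1$.
\end{lemma}

\begin{proof}
Take $\cE:=\exp\{-I-\frac12\langle I\rangle\}$, where
$I:=\int_0^t\langle Q^{-1}h,dW\rangle$. The identity follows from Girsanov's
theorem and pathwise uniqueness. As $\langle I\rangle\le\kappa$, we have
$\bbE\,\cE^{-1}\le e^\kappa\bbE e^{I-\langle I\rangle/2}=e^\kappa$. For
$\kappa\le1$ also $\bbP[\cE<1/e]\le\bbP[I>1/2]\le e^{-1/(8\kappa)}$.
\end{proof}

The next lemma is deterministic. It removes a discrepancy between two
trajectories in a prescribed time.

\begin{lemma}\label{steer}
There is $c_0\in(0,1)$ with the following property. Suppose that $A\ge1$,
$0<T\le\theta\le c_0A^{-2}$ and $\om\in C([0,T];H^s)$ satisfies
$|\om_r|_s\le3A$. Let $E$ be the orthogonal projection on any set of modes
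$e_k$, let $d=Ed$, $|d|_s\le1$, and put $\chi_r:=1-r/\theta$. Then the equation
$$
\partial_rD=\Delta D-E[B(\om,D)+B(D,\om)+\chi B(D,D)],\qquad D_0=d,
$$
has a unique solution on $[0,T]$, which depends on $\om$ in a non-anticipating
way, and
\begin{equation}\label{D-est}
\sup_{r\le T}|D_r|_s^2+\int_0^T|D_r|_{s+1}^2dr\le C|d|_s^2 .
\end{equation}
The function $U:=\chi D$ satisfies
\begin{equation}\label{U-eq}
\partial_rU=\Delta U-E[B(\om+U,\om+U)-B(\om,\om)]-\theta^{-1}D .
\end{equation}
\end{lemma}

\begin{proof}
Local existence and uniqueness in $H^s$ follow from \eqref{prod} by the
contraction principle. The same inequality gives
$$
\frac d{dr}|D|_s^2+|D|_{s+1}^2\le C(A^2+|D|_s^2)|D|_s^2 .
$$
For small $c_0$ this keeps $|D|_s\le2|d|_s$ on $[0,T]$, and \eqref{D-est}
follows. Equation \eqref{U-eq} is obtained by differentiating $\chi D$.
\end{proof}

\begin{lemma}\label{harnack}
Suppose that $A$ is sufficiently large, $|x|_s\le A$, $|x-x'|_s\le A^{-4}$ and
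$t\ge c_0A^{-2}$. Then for all Borel $F\subset H$
$$
P^t(x,F)\le e\,P^t(x',F)+e^{-cA^4}.
$$
\end{lemma}

\begin{proof}
Put $\theta:=c_0A^{-2}$, $\om:=\om^x$ and
$T:=\theta\wedge\inf\{r:|Z_r|_s\ge A\}$. By \eqref{prod} the function
$v:=\om-Z$ satisfies $\frac d{dr}|v|_s^2\le C|\om|_s^4$. Decreasing $c_0$ if
necessary, we get $|\om|_s\le3A$ on $[0,T]$.

Apply Lemma \ref{steer} with $E=I$ and $d=x'-x$. Let $\tilde\om:=\om+\chi D$ on
$[0,T]$, and let $\tilde\om$ follow \eqref{nse} afterwards. Then $\tilde\om$
starts at $x'$ and solves \eqref{nse} with the additional drift
$h=-\theta^{-1}D1_{[0,T]}$. By \eqref{D-est} we can take
$\kappa=C\theta^{-2}A^{-8}\le CA^{-4}$ in Lemma \ref{girsanov}. Since
$\tilde\om_\theta=\om_\theta$ on $[T=\theta]$, for $0\le\varphi\le1$ we have
$$
P^\theta\varphi(x)\le\bbP[T<\theta]+\bbP[\cE<1/e]
+e\,\bbE[\cE\varphi(\tilde\om_\theta)]
\le e^{-cA^4}+e\,P^\theta\varphi(x'),
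$$
where we have used \eqref{borell}. Now take $\varphi=P^{t-\theta}1_F$.
\end{proof}

\section{Proofs of parts 1) and 2) of Theorem \ref{main}}\label{sec-upper}

\subsection{Pathwise estimates on a short time interval}
For large $L$ define
$$
\tau_L:=\frac1{L\log L},\qquad \mathcal B_L:=\{x:|x|_1\le L\},\qquad
G_L:=\Big[\sup_{r\le\tau_L}|Z_r|_{\bar s}\le\sqrt L\Big].
$$
By \eqref{borell},
\begin{equation}\label{GL}
\bbP[G_L^c]\le e^{-cL^2\log L}\le\tfrac12e^{-L^2}.
\end{equation}

\begin{lemma}\label{pathwise}
There is $a\ge1$ such that for all large $L$, on the event $G_L$, and for all
$x,x'\in\mathcal B_L$:
\begin{enumerate}
\item[(i)] $|\om^x_r|_1\le2L$ for $r\le\tau_L$,
\item[(ii)] $|\om^x_{\tau_L/2}|_{\bar s}\le L^a$,
\item[(iii)] the difference $\xi:=\om^x-\om^{x'}$ satisfies
$|\xi_{r+h}|\le2h^{-1/2}|\xi_r|_{-1}$ whenever $0\le r<r+h\le\tau_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
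Write $\tau=\tau_L$ and $p=\log L\ge4$, and let $p'$ be the conjugate exponent.
Suppose that $|y|_1\le2L$ and that $f\in H^1$ is a zero mean vector field. The
Hausdorff--Young inequality gives $\|\nabla\cK y\|_{L^p}\le C\sqrt p\,L$.
Interpolation between $L^2$ and $L^4$ gives
$\|f\|_{L^{2p'}}^2\le C|f|^{2/p'}|f|_1^{2/p}$. By H\"older's and Young's
inequalities,
\begin{equation}\label{tri}
\int_{\bbT^2}|\nabla\cK y|\,|f|^2\le\tfrac14|f|_1^2+\ell|f|^2,
\qquad \ell:=CL\sqrt{\log L},
\end{equation}
because $(C\sqrt pL)^{p'}\le C'L\sqrt{\log L}$. Note that $\ell\tau\to0$ as
$L\to+\infty$.

(i) The function $v=\om-Z$ solves $\partial_rv=\Delta v-B(\om,v)-B(\om,Z)$. As
$\cK\om$ is divergence free,
$|\langle B(\om,v),\Delta v\rangle|\le\int|\nabla\cK\om||\nabla v|^2$. As long
as $|\om|_1\le2L$ we also have
$|B(\om,Z)|\le\|\cK\om\|_{L^\infty}|Z|_1\le CL^{3/2}$. Hence, by \eqref{tri},
$$
\frac d{dr}|v|_1^2\le2\ell|v|_1^2+CL^3 .
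$$
Thus $|v|_1^2\le e^{2\ell\tau}(L^2+CL^3\tau)\le(3L/2)^2$, so that
$|\om|_1\le3L/2+\sqrt L<2L$. By continuity the bound persists up to time $\tau$.

(ii) Suppose that $1\le\alpha\le\bar s$ and that $|\om|_\alpha$ is bounded by a
power of $L$ on $[r_0,\tau]$. Duhamel's formula and \eqref{prod} give
$$
|v_r|_{\alpha+1/2}\le C(r-r_0)^{-1/4}|v_{r_0}|_\alpha
+C\int_{r_0}^r(r-r')^{-3/4}|\om_{r'}|_\alpha^2\,dr' .
$$
So $|\om|_{(\alpha+1/2)\wedge\bar s}$ is bounded by a power of $L$ on
$[r_0+\tau/(4\bar s),\tau]$. Starting from (i), we reach the exponent $\bar s$
in at most $2\bar s$ steps.

(iii) The energy identity for the velocity $\cK\xi$, together with \eqref{tri},
yields
\begin{equation}\label{diff1}
\frac d{dr}|\xi|_{-1}^2+|\xi|^2\le2\ell|\xi|_{-1}^2 .
\end{equation}
Splitting the Fourier series at $|k|=L$ we get
$\|\cK\xi\|_{L^\infty}\le C(\sqrt{\log L}\,|\xi|+L^{-1}|\xi|_1)$. Therefore,
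after enlarging the constant in $\ell$,
$$
\frac12\frac d{dr}|\xi|^2=-|\xi|_1^2-\langle B(\xi,\om^x),\xi\rangle
\le-|\xi|_1^2+2L\|\cK\xi\|_{L^\infty}|\xi|\le\ell|\xi|^2 .
$$
Combining this with \eqref{diff1} we obtain
$$
h|\xi_{r+h}|^2\le e^{2\ell\tau}\int_r^{r+h}|\xi_{r'}|^2dr'
\le e^{4\ell\tau}|\xi_r|_{-1}^2\le4|\xi_r|_{-1}^2 . \qedhere
$$
\end{proof}

\subsection{Domination of the transition probabilities}

\begin{prop}\label{domination}
For every large $L$ there is a measure $m_L$ on $H$ such that
$m_L(H)\le\exp\{CL\log^3L\}$ and
$$
P^{\tau_L}(x,F)\le m_L(F)+e^{-L^2}
$$
for all $x\in\mathcal B_L$ and all Borel $F\subset H$.
\end{prop}

\begin{proof}
We use the classical entropy bound for the embedding $H\subset H^{-1}$ in two
dimensions, see \cite{ET}: the unit ball of $H$ can be split into at most
$\exp\{C\delta^{-2}\}$ sets of $H^{-1}$-diameter at most $\delta\in(0,1)$.

Fix a realization of the noise in $G_L$. Put $\tau=\tau_L$,
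$n=\lceil J\log L\rceil$ and $h=\tau/(2n)$, where $J$ is a constant to be chosen.
Suppose that the solutions issued from a subset of $\mathcal B_L$ form, at time
$jh$, a set of $H^{-1}$-diameter at most $d$. By Lemma \ref{pathwise} (iii), at
time $(j+1)h$ they lie in a ball of $H$ of radius $2d/\sqrt h$. So the subset
splits into at most $e^{C/h}$ parts, for each of which the $H^{-1}$-diameter at
time $(j+1)h$ is at most $d/2$. After $n$ steps we find that
$$
\mathcal X:=\{\om^x_{\tau/2}:x\in\mathcal B_L\}
$$
is a union of at most $e^{Cn/h}\le\exp\{CJ^2L\log^3L\}$ sets of
$H^{-1}$-diameter at most $d_n:=2^{1-n}L$.

We now select a net in $\mathcal X$ that is a measurable function of the noise.
Take a deterministic sequence $(x_i)$ that is dense in $\mathcal B_L$ for the
norm $|\cdot|_{-1}$. Go through the points $\om^{x_i}_{\tau/2}$ in order, and
keep a point if its $H^{-1}$-distance from all those kept before exceeds $d_n$.
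No two of the kept points $y_1,y_2,\dots$ belong to the same set of the cover,
which bounds their number. By \eqref{diff1}, every point of $\mathcal X$ is
within $H^{-1}$-distance $2d_n$ of some $y_j$. By Lemma \ref{pathwise} (ii) and
interpolation, its $H^s$-distance from $y_j$ is at most
$$
(2d_n)^\epsilon(2L^a)^{1-\epsilon},\qquad
\epsilon:=\frac{\bar s-s}{\bar s+1}.
$$
We fix $J$ so large that this does not exceed $L^{-4a}$. Lemma \ref{harnack},
with $A=L^a$ and $t=\tau/2$, shows that on $G_L$
$$
P^{\tau/2}(\om^x_{\tau/2},F)\le e\sum_jP^{\tau/2}(y_j,F)+e^{-cL^4},
\quad\forall\,x\in\mathcal B_L .
$$
Take expectations and use \eqref{GL} and the Markov property. The assertion
follows with $m_L:=e\,\bbE\big[1_{G_L}\sum_jP^{\tau/2}(y_j,\cdot)\big]$.
\end{proof}

\subsection{A square integrable kernel}
For $t\in(0,1]$ and $x\in H$ define
\begin{equation}\label{w}
w:=\frac{V(\om^x_t)}{V(x)}\exp\Big\{\frac\eta2\int_0^t|\om^x_r|_1^2dr\Big\},
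\qquad \lambda_x(F):=\bbE[w\,1_F(\om^x_t)] .
\end{equation}
The measure $\lambda_x$ dominates $V(x)^{-1}V(y)P^t(x,dy)$. The exponential
factor in $w$ is included for the needs of Section \ref{sec-appl}.

\begin{prop}\label{kernel}
For each $t\in(0,1]$ there is a probability measure $m$ such that
$\lambda_x(dy)=k(x,y)m(dy)$ for all $x\in H$, and
$$
\sup_{x\in H}\int k(x,y)^2m(dy)\le\exp\Big\{\frac Ct\log^6\frac et\Big\}.
$$
\end{prop}

\begin{proof}
Let $L_t:=\lceil\max\{L_0,4/t\}\rceil$, where $L_0$ is so large that the
preceding results hold for $L\ge L_0$. For an integer $L\ge L_t$ put
$T:=\inf\{r:|\om^x_r|_1\le L\}$. From \eqref{lyap}, with $a=4\eta$ and $a=\eta$
respectively,
\begin{equation}\label{w-est}
\bbE w^4\le C,\qquad \bbE[w,\,T>t/2]\le Ce^{-\eta tL^2/4}.
\end{equation}

Write $\tau=\tau_{2L}$, so that $\tau\le t/4$. On $[T\le t/2]$ we have
$\om^x_T\in\mathcal B_L$. By the strong Markov property, Lemma \ref{pathwise} (i)
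and \eqref{GL}, the solution then stays in $\mathcal B_{2L}$ during
$[T,T+\tau]$, except on an event of probability at most $e^{-L^2}$. This
interval contains a point $j\tau$ with $(j+1)\tau\le t$. Applying Proposition
\ref{domination} at each of these deterministic times, and summing over $j$,
we get
$$
\bbP[\om^x_t\in F,\,T\le t/2]\le\bar m_L(F)+2e^{-L^2},\qquad
\bar m_L:=\sum_{j\ge0:\,(j+1)\tau\le t}m_{2L}P^{t-(j+1)\tau}.
$$
Together with \eqref{w-est} and H\"older's inequality this gives
\begin{equation}\label{set-ineq}
\lambda_x(F)\le C\bar m_L(F)^{3/4}+Ce^{-ctL^2},\quad\forall\,x\in H,\ L\ge L_t.
\end{equation}

Define $m:=\sum_{L\ge L_t}2^{L_t-L-1}\bar m_L/\bar m_L(H)$. Then
$\bar m_L\le R_Lm$, with $R_L:=\exp\{CL\log^3L\}$. Letting $L\to+\infty$ in
\eqref{set-ineq} we see that $\lambda_x\ll m$. The density $k$ can be chosen
jointly measurable, since $H$ is Polish. For $b>0$ let
$F_b:=\{y:k(x,y)>b\}$ and $u(b):=\lambda_x(F_b)$. Then $m(F_b)\le u(b)/b$, and
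\eqref{set-ineq} yields $u(b)\le C(R_Lu(b)/b)^{3/4}+Ce^{-ctL^2}$. By Young's
inequality,
$$
u(b)\le C(R_L/b)^3+Ce^{-ctL^2}.
$$
We use this bound for $R_L^2\le b<R_{L+1}^2$, where its first term is at most
$Cb^{-3/2}$. For $b<R_{L_t}^2$ we use $u(b)\le C$. The result is
$$
\int k(x,y)^2m(dy)=\int_0^\infty u(b)\,db
\le CR_{L_t}^2+C\sum_{L\ge L_t}R_{L+1}^2e^{-ctL^2}.
$$
If $L\ge C_1t^{-1}\log^3(e/t)$, with $C_1$ large, the $L$-th term of the series
is at most $e^{-ctL^2/2}$. Each of the remaining terms, as well as $R_{L_t}^2$,
is at most $\exp\{Ct^{-1}\log^6(e/t)\}$.
\end{proof}

\subsection{The end of the proof}
The spectral conclusions come from the following general fact, whose proof is
given in Appendix \ref{app}.

\begin{prop}\label{abstract}
Suppose that $\{T^t,\,t\ge0\}$ is a semigroup of operators on $B_b$, bounded
uniformly for $t\le1$, such that $t\mapsto T^tf(x)$ is measurable. Assume that
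for each $t\in(0,1]$
$$
T^tf(x)=\int k_t(x,y)f(y)m_t(dy),\qquad
\Theta(t):=\sup_x\int|k_t(x,y)|^2m_t(dy)<\infty,
$$
with a probability measure $m_t$ and a jointly measurable $k_t$. Then such a
representation exists for all $t>0$, the operators $T^t$, $t>0$, are compact,
and there are resonances $z_j$ and projections $\Pi_z$ for which the expansion
\eqref{exp-R} and the properties listed before it hold on $B_b$. Each $\Pi_z$
has the form $\sum_if_i\langle\varsigma_i,\cdot\rangle$, where the sum is finite
and the $\varsigma_i$ are complex measures. Finally,
$$
\sum_je^{2t\Re z_j}\le\Theta(t),\qquad
\sum_je^{2tz_j}=\iint k_t(x,y)k_t(y,x)m_t(dx)m_t(dy).
$$
\end{prop}

By Proposition \ref{kernel} this applies to $T^tf:=V^{-1}P^t(Vf)$. We obtain
compactness of $P^t$ on $B_V$, the expansion \eqref{exp-R}, and
\begin{equation}\label{upper}
\sum_je^{2t\Re z_j}\le\exp\Big\{\frac Ct\log^6\frac et\Big\},\qquad t\in(0,1].
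\end{equation}
We have $p_t(x,y)=V(x)k_t(x,y)/V(y)$, and the weights cancel in the product
$p_t(x,y)p_t(y,x)$. This proves \eqref{trace} for $m=m_t$. The right hand side
of \eqref{trace} does not change if $m$ is replaced by a measure $m'$ with
$m\ll m'$. Hence it is the same for all admissible $m$, and part 2) follows.

It remains to check the last assertions of part 1). Since $P^t1=1$, the number
$0$ is a resonance. Suppose that $z\in\Res$ and $\Re z\ge0$, and let
$\varsigma\ne0$ belong to the range of the adjoint of $\Pi_z$. It is a complex
measure with $\langle|\varsigma|,V\rangle<\infty$. For $\varphi$ as in
\eqref{erg}, the function $\langle\varsigma,P^t\varphi\rangle$ is $e^{zt}$ times
a polynomial, and it converges to $\varsigma(H)\langle\mu_*,\varphi\rangle$.
Such functions $\varphi$ separate measures, so $z=0$ and
$\varsigma=\varsigma(H)\mu_*$. This identifies $\Pi_0$ and shows that
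$\langle\mu_*,V\rangle<\infty$.

Finally, for bounded $f$ the functions $\Pi_zf$ are determined by the
asymptotics of $P^tf(x)$, so they do not depend on $\eta$. They fill the range
of $\Pi_z$, because bounded functions separate measures. \qed

\section{Proof of part 3) of Theorem \ref{main}}\label{sec-lower}

The upper bound in \eqref{trace-bds} is \eqref{upper}. Our main task is to
bound the integral in \eqref{trace} from below. Throughout this section $t$ is
small and
$$
\tau:=t^{5/4},\qquad M:=t^{-3/4}.
$$
We denote by $E_\le$ and $E_>$ the projections on the modes $|k|\le M$ and
$|k|>M$.

\subsection{A symmetric law on pairs of states}
Extend $W$ to negative times and let $\{Y_r,\,r\in\bbR\}$ be the stationary
solution of $dY=\Delta Y\,dr+Q\,dW$. Put
$\xi_k(x):=\sqrt2\,|k|q_k^{-1}\langle x,e_k\rangle$. The processes $\xi_k(Y_r)$
are independent, centered and Gaussian, with covariances $e^{-|k|^2|r-r'|}$.
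The law of $(Y_0,Y_r)$ has a positive, symmetric density $g_r$ with respect to
the product of its marginals. It is the product over $k$ of the Mehler kernels
\begin{equation}\label{mehler}
\frac1{\sqrt{1-a^2}}
\exp\Big\{-\frac{a^2\xi^2-2a\xi\xi'+a^2\xi'^2}{2(1-a^2)}\Big\},
\qquad a=e^{-|k|^2r}.
\end{equation}

Let $\mathbf S$ be the law of the segment $\{Y_r,\,r\in[-\tau,0]\}$ in
$C([-\tau,0];H^s)$. On pairs of segments consider the probability measures
\begin{align*}
\mathbf G(d\zeta,d\zeta')&:=g_t(\zeta_0,\zeta'_0)\,
\mathbf S(d\zeta)\mathbf S(d\zeta'),\\
\mathbf G'(d\zeta,d\zeta')&:=g_{t-\tau}(\zeta_0,\zeta'_{-\tau})\,
\mathbf S(d\zeta)\mathbf S(d\zeta').
\end{align*}
The first is symmetric and has both marginals equal to $\mathbf S$. By the
Markov property, the second is the joint law of the segments of $Y$ over
$[-\tau,0]$ and $[t-\tau,t]$.

\begin{lemma}\label{entropy}
The relative entropy of $\mathbf G$ with respect to $\mathbf G'$ is at most
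$Ct^{-3/4}$.
\end{lemma}

\begin{proof}
Both laws are products over $k$. Fix $k$ and put $a=e^{-|k|^2t}$,
$b=e^{-|k|^2\tau}$ and $a'=a/b$. Under $\mathbf G$ the variable
$\xi_k(\zeta_0)$ has correlation $a$ with $\xi_k(\zeta'_0)$ and correlation $ab$
with $\xi_k(\zeta'_{-\tau})$. By \eqref{mehler} the contribution of this mode
equals
$$
\frac12\log\frac{1-a'^2}{1-a^2}+\frac{a'^2(1-b^2)}{1-a'^2}
\le\frac{2|k|^2\tau}{e^{|k|^2t}-1}.
$$
Here we have used $a'>a$ and $\tau\le t/2$. The sum over $k$ is at most
$C\tau t^{-2}=Ct^{-3/4}$.
\end{proof}

Next we correct the high modes of $Y$. Fix $A\ge1$, independent of $t$, such
that $\bbP[\sup_{|r|\le1}|Y_r|_s>A]\le1/16$. Given a continuous path $\zeta$ with
$|\zeta_r|_s\le6A$, consider the equation
\begin{equation}\label{high}
\partial_ry=\Delta y-E_>B(\zeta+y,\zeta+y),
\end{equation}
with zero initial value. Its solution satisfies $y=E_>y$, so $|y|_{s+1}\ge M|y|_s$.
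By \eqref{prod}, as long as $|y|_s\le1$ we have
$\frac d{dr}|y|_s^2+M^2|y|_s^2\le C$. Consequently, for small $t$ the solution
exists wherever the bound on $\zeta$ holds, and
\begin{equation}\label{y-est}
|y_r|_s\le C/M .
\end{equation}

Call a segment $\zeta$ \emph{good} if $\sup_{[-\tau,0]}|\zeta|_s\le A$. For a good
segment put $\Psi(\zeta):=\zeta_0+y_0$, where $y$ solves \eqref{high} with
$y_{-\tau}=0$. For other segments put $\Psi(\zeta):=\zeta_0$. Let $\pi$ be the
law of $(\Psi(\zeta),\Psi(\zeta'))$ under $\mathbf G$. It is symmetric. If $\pi_0$
denotes its marginal, then $\pi\ll\pi_0\otimes\pi_0$.

\begin{lemma}\label{inform}
For small $t$ there is a set $S_0\subset H\times H$ such that
$\pi(S_0)\ge9/10$ and $(\pi_0\otimes\pi_0)(S_0)\le e^{-c/t}$.
\end{lemma}

\begin{proof}
Let $n\ge c/t$ be the number of modes with $|k|\le t^{-1/2}$, and
$$
S_0:=\Big\{(x,y):\sum_{|k|\le t^{-1/2}}\xi_k(x)\xi_k(y)\ge n/4\Big\}.
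$$
For these modes $\xi_k(\Psi(\zeta))=\xi_k(\zeta_0)$. Under $\pi$ the pairs
$(\xi_k(x),\xi_k(y))$ are therefore independent and Gaussian, with unit
variances and correlation at least $e^{-1}>1/4$. Chebyshev's inequality gives
the first bound. Under $\pi_0\otimes\pi_0$ all $2n$ variables are independent,
and the exponential Chebyshev inequality gives
$(\pi_0\otimes\pi_0)(S_0)\le e^{-n/16}(15/16)^{-n/2}\le e^{-n/40}$.
\end{proof}

\subsection{The cost of following the symmetric law}

\begin{prop}\label{cost}
For small $t$ and every Borel $S\subset H\times H$ with $\pi(S)\ge1/4$,
$$
(\pi_0\otimes P^t)(S)\ge\delta_t:=\exp\{-Ct^{-3/4}\}.
$$
\end{prop}

\begin{proof}
\emph{Step 1: an event for the linear process.} Let $S'$ be the set of pairs of
good segments with $(\Psi(\zeta),\Psi(\zeta'))\in S$. Then
$\mathbf G(S')\ge1/4-2/16=1/8$. The entropy inequality says that
$\mathbf G(S')\log(1/\mathbf G'(S'))$ does not exceed the relative entropy plus
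$\log2$. By Lemma \ref{entropy}, $\mathbf G'(S')\ge\exp\{-Ct^{-3/4}\}$.

From now on $\zeta$ and $\zeta'$ are the segments of $Y$ over $[-\tau,0]$ and
$[t-\tau,t]$. For $r\in[0,t-\tau]$ we can write
$$
Y_r=Y^{\rm br}_r+\alpha_rY_0+\alpha'_rY_{t-\tau},
$$
where the bridge $Y^{\rm br}$ is independent of $(\zeta,\zeta')$. The operators
$\alpha_r,\alpha_r'$ are diagonal, with entries
$\sinh(|k|^2(t-\tau-r))/\sinh(|k|^2(t-\tau))$ and
$\sinh(|k|^2r)/\sinh(|k|^2(t-\tau))$, which lie in $[0,1]$. In particular
$\sup|Y^{\rm br}|_s\le3\sup_{[0,1]}|Y|_s$. The event
$$
\mathcal A:=\big[(\zeta,\zeta')\in S',\ \sup|Y^{\rm br}|_s\le3A\big]
$$
thus satisfies $\bbP[\mathcal A]\ge\mathbf G'(S')/2$, and on this event
$|Y|_s\le5A$ throughout $[-\tau,t]$.

\emph{Step 2: a controlled trajectory.} Put $T:=0$ if $\zeta$ is not good, and
$T:=t\wedge\inf\{r\ge0:|Y_r|_s\ge6A\}$ otherwise. We construct an adapted process
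$\tilde\om$ with $\tilde\om_0=\Psi(\zeta)$. The formulas below are used up to
the stopping time $T$, after which $\tilde\om$ follows \eqref{nse}.

Let $y$ solve \eqref{high} along the path $Y$, with $y_{-\tau}=0$, and put
$\tilde\om:=Y+y$ on $[0,t-\tau]$. Let $y'$ solve the same equation on
$[t-\tau,t]$, with $y'_{t-\tau}=0$. On this last interval apply Lemma
\ref{steer}, with $\om=Y+y'$, $E=E_>$, $\theta=\tau$, $d=y_{t-\tau}$ and $3A$ in
place of $A$. Put there $\tilde\om:=Y+y'+\chi D$. The two pieces agree at time
$t-\tau$. By \eqref{high} and \eqref{U-eq}, $\tilde\om$ solves \eqref{nse} with
the additional drift
$$
h=\big[E_\le B(\tilde\om,\tilde\om)-\tau^{-1}D\,1_{[t-\tau,t]}\big]1_{[0,T]} .
$$
On $\mathcal A$ we have $T=t$ and $\tilde\om_t=Y_t+y'_t=\Psi(\zeta')$. Hence
$(\tilde\om_0,\tilde\om_t)\in S$ on $\mathcal A$.

\emph{Step 3: the size of the control.} Up to time $T$ the norm $|\tilde\om|_s$ is
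bounded by a constant. By \eqref{prod} and \eqref{ss},
$$
\int_0^T|E_\le B(\tilde\om,\tilde\om)|_\beta^2\,dr
\le CtM^{2(\beta-s+1)}\le CtM^{11/5}=Ct^{-13/20}.
$$
Since $D=E_>D$, estimates \eqref{D-est} and \eqref{y-est} give, when
$T>t-\tau$,
$$
\tau^{-2}\int_{t-\tau}^T|D|_\beta^2\,dr
\le C\tau^{-2}M^{2(\beta-s-1)}M^{-2}\le Ct^{-5/2}M^{-19/5}=Ct^{7/20}.
$$
So Lemma \ref{girsanov} applies with $\kappa=Ct^{-3/4}$. By the Cauchy--Schwarz
inequality,
$$
(\pi_0\otimes P^t)(S)\ge\bbE[\cE1_{\mathcal A}]
\ge\frac{\bbP[\mathcal A]^2}{\bbE\,\cE^{-1}}\ge\exp\{-Ct^{-3/4}\}. \qedhere
$$
\end{proof}

\subsection{The lower bound on the trace}
We may take the measure $m$ in \eqref{trace} such that $\pi_0\ll m$. Let $\rho$
be the density of $\pi_0$, and let $\Phi$ be a symmetric version of the density
of $\pi$ with respect to $m\otimes m$. Consider the set
$$
S_1:=\{(x,y):\rho(x)p_t(x,y)<\delta_t\Phi(x,y)\}.
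$$
We have $(\pi_0\otimes P^t)(S_1)<\delta_t$, so Proposition \ref{cost} forces
$\pi(S_1)<1/4$. By symmetry of $\pi$ the same bound holds for the set $S_1^*$
obtained by exchanging $x$ and $y$. With $c$ as in Lemma \ref{inform}, put
$$
S_2:=\{(x,y):\Phi(x,y)<\tfrac1{10}e^{c/t}\rho(x)\rho(y)\}.
$$
Then $\pi(S_2)\le\pi(S_0^c)+\frac1{10}e^{c/t}(\pi_0\otimes\pi_0)(S_0)\le1/5$.
The complement of $S_1\cup S_1^*\cup S_2$ thus has $\pi$-measure at least $3/10$.
At $\pi$-almost every point of this complement $\rho(x)\rho(y)>0$ and
$$
p_t(x,y)p_t(y,x)\ge\frac{\delta_t^2\,\Phi(x,y)^2}{\rho(x)\rho(y)}
\ge\tfrac1{10}\delta_t^2e^{c/t}\,\Phi(x,y).
$$
Integrating and using \eqref{trace}, we conclude that for small $t$
$$
\sum_je^{2tz_j}\ge\tfrac3{100}\exp\{ct^{-1}-Ct^{-3/4}\}\ge e^{c/(2t)}.
$$
This completes the proof of \eqref{trace-bds}.

\subsection{Proof of \eqref{count}}
We have $N(R)\le e^{2tR}\sum_je^{2t\Re z_j}$. Choosing $t=R^{-1/2}\log^3R$ in
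\eqref{upper} we get $\log N(R)\le C_*\sqrt R\log^3R$ for large $R$ and some
constant $C_*$.

For the lower bound take $t:=C_*R^{-1/2}\log^3R$. The function
$R^{-1/2}\log^3R$ is eventually decreasing, so $N(R')\le e^{tR'}$ for all
$R'\ge R$, if $R$ is large. Hence, for large $R$,
$$
\sum_{\Re z_j<-R}e^{2t\Re z_j}\le\sum_{n\ge0}N(R+n+1)e^{-2t(R+n)}
\le\frac{e^{t-tR}}{1-e^{-t}}\le1 .
$$
Each of the other $N(R)$ terms of $\sum_je^{2t\Re z_j}$ is at most $1$. By
\eqref{trace-bds} we get $N(R)\ge e^{c/t}-1$, which is the required estimate.
\qed

\section{Applications}\label{sec-appl}

\subsection{The optimal rate of mixing}
By Theorem \ref{main} the number
$$
\gamma_*:=-\max\{\Re z:z\in\Res,\ z\ne0\}
$$
is well defined, positive and finite. Let ${\rm Lip}_b(H)$ be the Banach space
of real, bounded Lipschitz functions on $H$.

\begin{thm}\label{rate}
For every $\gamma<\gamma_*$ there is $C>0$ such that
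$$
|P^tf(x)-\langle\mu_*,f\rangle|\le Ce^{-\gamma t}\|f\|_VV(x),
\quad\forall\,f\in B_V,\ x\in H,\ t\ge0.
$$
For $f$ in a dense $G_\delta$ subset of ${\rm Lip}_b(H)$ every resonance occurs
in the expansion of $P^tf$, that is, $\Pi_zf\ne0$ for all $z\in\Res$. For such
$f$ there is $x\in H$ for which
$e^{\gamma t}|P^tf(x)-\langle\mu_*,f\rangle|$ is unbounded whenever
$\gamma>\gamma_*$.
\end{thm}

\begin{proof}
The first claim follows from \eqref{exp-R}. Each $\Pi_z$ is given by measures,
so its kernel in ${\rm Lip}_b(H)$ is a proper closed subspace. Baire's theorem
gives the second claim. For the third, choose $z\in\Res$ with
$\Re z=-\gamma_*$ and $x$ with $\Pi_zf(x)\ne0$. Then apply \eqref{exp-R} with
$R=\gamma$, and recall that a non-zero sum of exponential polynomials that
contains an exponent with real part greater than $-\gamma$ is not
$O(e^{-\gamma t})$.
\end{proof}

In particular, let $d_1$ be the Wasserstein distance of any metric that
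dominates $|x-y|$ and for which $\mu_*$ has a finite first moment. If the
contraction hypothesis of \cite{KW},
$$
d_1(\mu P^t,\mu'P^t)\le\hat c\,e^{-\gamma t}d_1(\mu,\mu'),
$$
holds, then necessarily $\gamma\le\gamma_*$. To see this, take $\mu=\delta_x$
and $\mu'=\mu_*$.

\subsection{Additive functionals}
Suppose that $\psi:H\to\bbR$ is Borel and $|\psi(x)|\le C(1+|x|)$. This covers
all Lipschitz observables. Put $S_T:=\int_0^T\psi(\om_r)dr$. The central limit
theorem concerns the leading terms of the variance and of the characteristic
function of $S_T$. We can now give all the terms.

\begin{thm}\label{additive}
Let $R>0$ be arbitrary.
\begin{enumerate}
\item[1)] If $\om_0$ has the law $\mu_*$ and $\langle\mu_*,\psi\rangle=0$, then
there are constants $\sigma^2,b$ and polynomials $a_z$ such that
$$
\bbE S_T^2=\sigma^2T+b+\sum_{z\in\Res\setminus\{0\},\ \Re z\ge-R}a_z(T)e^{zT}
+O(e^{-RT}).
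$$
\item[2)] For each $\theta\in\bbC$ there is a set $\Res_\theta\subset\bbC$,
independent of $R$ and $x$, such that if $\om_0=x$, then
$$
\bbE\,e^{\theta S_T}=\sum_{z\in\Res_\theta,\ \Re z\ge-R}a_{z,\theta,x}(T)e^{zT}
+O(e^{-RT}),
$$
with polynomials $a_{z,\theta,x}$. For large $R$ the sum has at most
$\exp\{C_\theta\sqrt R\log^3R\}$ terms.
\end{enumerate}
\end{thm}

\begin{proof}
1) Take $\eta=\eta_0/2$, so that $|\psi|V$ is $\mu_*$-integrable. By
\eqref{exp-R} the correlation function $c(t):=\langle\mu_*,\psi P^t\psi\rangle$
is a sum of exponential polynomials over the non-zero resonances with
$\Re z\ge-R$, up to an error $O(e^{-Rt})$. Insert this into the last term of
$$
\bbE S_T^2=2T\int_0^\infty c(t)dt-2\int_0^\infty tc(t)dt
+2\int_T^\infty(t-T)c(t)dt .
$$

2) We have $|\theta\psi(x)|\le\frac\eta2|x|_1^2+C_\theta$. So for $t\le1$ the
kernel of the semigroup
$$
T^tf(x):=V(x)^{-1}\bbE\big[e^{\theta S_t}(Vf)(\om^x_t)\big]
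$$
is dominated in absolute value by $e^{C_\theta}\lambda_x$, see \eqref{w}.
Propositions \ref{kernel} and \ref{abstract} apply, and we take $f=1/V$. The
number of terms is estimated as in the upper bound in \eqref{count}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{abstract}}\label{app}

For $t>1$ we can take $m_t=m_1$ and $k_t(\cdot,y):=\int T^{t-1}(\cdot,dx')k_1(x',y)$,
where $T^{t-1}(x,dx')$ is the complex measure representing $T^{t-1}$. Then
$\Theta(t)<\infty$ by Minkowski's inequality.

Write $T^t=A_tJ_t$, where $J_t:B_b\to L^2(m_t)$ is the natural map and
$A_t:L^2(m_t)\to B_b$ is the integral operator with kernel $k_t$. Both are
bounded. The operator $K_t:=J_tA_t$ on $L^2(m_t)$ is Hilbert--Schmidt, with
squared Hilbert--Schmidt norm at most $\Theta(t)$. Hence $T^{2t}=A_tK_tJ_t$ is
compact for every $t>0$.

Fix $R$ and let $\Pi^{(R)}$ be the Riesz projection of $T^1$ that corresponds to
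the eigenvalues of modulus at least $e^{-R}$. It has finite rank and commutes
with all $T^t$. On its range the $T^t$ form a measurable, locally bounded
semigroup of invertible matrices, so they equal $e^{tG}$ for some matrix $G$.
On its kernel $T^1$ has spectral radius less than $e^{-R}$, and therefore
$$
\|T^t(I-\Pi^{(R)})\|\le C_Re^{-Rt}.
$$
The eigenvalues $z$ of $G$ and the corresponding spectral projections $\Pi_z$
are consistent for different $R$, and they have the required properties. Since
$T^1$ is invertible on the range of $\Pi_z$, we can write
$\Pi_z=(T^1|_{{\rm ran}\,\Pi_z})^{-1}\Pi_zA_1J_1$. Thus $\Pi_z$ is given by
finitely many functionals on $L^2(m_1)$, that is, by complex measures.

As $R$ is arbitrary, the non-zero eigenvalues of $T^t$, counted with algebraic
multiplicity, are exactly the numbers $e^{tz_j}$. They are also the non-zero
eigenvalues of $K_t$. Indeed, for $\lambda\ne0$ and $n\ge1$ the map $J_t$ is a
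bijection of $\ker(A_tJ_t-\lambda)^n$ onto $\ker(J_tA_t-\lambda)^n$. Schur's
inequality for the eigenvalues of a Hilbert--Schmidt operator now gives
$\sum_j|e^{tz_j}|^2\le\Theta(t)$. The operator $K_t^2$ is of trace class, and
Lidskii's theorem gives
$$
\sum_je^{2tz_j}=\operatorname{tr}K_t^2
=\iint k_t(x,y)k_t(y,x)m_t(dx)m_t(dy).
$$
For both results see Chapters 1--3 of \cite{Sim}. \qed

\end{document}
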